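\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{On the number of generators of homogeneous licci ideals}
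\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Huneke, Polini, and Ulrich that the number of generators of a homogeneous licci ideal is at most the largest last shift in its minimal free resolution. The result holds in every codimension and over every field.
\end{abstract}
\maketitle

\section{Introduction}

Liaison studies an ideal through what remains of a complete intersection once that ideal is removed. In a Gorenstein ring, proper ideals $I$ and $J$ are {\it linked} if
\[
J=\mathfrak a:I\qquad\text{and}\qquad I=\mathfrak a:J
\]
for an ideal $\mathfrak a$ generated by a regular sequence, and $I$ is {\it licci} if a finite chain of links joins it to a complete intersection. Perfect ideals of height two and Gorenstein ideals of height three in a regular local ring are the basic examples. This paper concerns the minimal number of generators $\mu(I)$ of a licci ideal.

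Let $I$ be a homogeneous licci ideal of height $c$ in a polynomial ring $S$ over a field, and let $D$ be the largest shift in the last module of the minimal free resolution of $S/I$. Huneke and Ulrich showed that $D>(c-1)\cdot{\rm indeg}(I)$ \cite[Corollary 5.13]{HU87}. Huneke, Polini, and Ulrich conjectured that
\[
\mu(I)\le D
\]
\cite[Conjecture 1.2]{HPU2}. In terms of the {\it deviation} $d(I)=\mu(I)-c$, this reads $d(I)\le\reg(S/I)$. In \cite{HPU1} they proved it for monomial ideals containing a monomial regular sequence of length $c$, and for $\reg(S/I)\le 2$. In \cite{HPU2} they treated further classes, among them ideals of height two, Gorenstein ideals of height three, ideals with nearly pure resolutions, and ideals containing a maximal regular sequence of quadrics. Related results on quadratic and monomial licci ideals are due to Mantero, Mastroeni, and McCullough \cite{MMM}.

We prove the conjecture in general. Write $\ell_i$ for the least integer such that the forms in $I$ of degree at most $\ell_i$ generate an ideal of height at least $i$. Our main result (Theorem~\ref{main}) is the pair of inequalities
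\[
\mu(I)\ \le\ \ell_1+\cdots+\ell_{c-1}+1\ \le\ D .
\]
The second one sharpens the bound of \cite{HU87}, since $\ell_1={\rm indeg}(I)$. As consequences, licci squarefree monomial ideals are of linear type, which is \cite[Conjecture 1.1]{HPU2}, and a licci ideal generated in a single degree $a$ has at most $(c-1)a+1$ generators (Corollary~\ref{cors}). For Gorenstein ideals the latter was a question of Huneke, recalled in \cite[Section 1]{HPU2}.

The conjecture has a local version, which asks whether
\[
\m^{d(I)}\not\subset I
\]
for every $\m$-primary licci ideal in a regular local ring $(R,\m)$ \cite[Conjecture 1.3]{HPU2}. We do not settle this version. However, our first inequality comes from a theorem valid in all regular local rings (Theorem~\ref{local}), which shows that $d(I)\le (c-1)(s-1)$ whenever $\m^s\subset I$.

We work in the framework introduced by Guerrieri, Ni, and Weyman \cite{GNW1,GNW2}. They describe licci ideals of height three in characteristic zero by means of a Kac--Moody algebra with a T-shaped diagram, attach pairs of partitions to them, and conjecture a similar classification in every height. The module $L$, the coordinates on its weights, and the interpretation of a link as an exchange of two arms of the diagram are taken from their work. We need only the existence of such a description, which we prove in Section~2. The descent in Section~4 is modeled on Noether's inequality for plane Cremona transformations.

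\section{Licci ideals and weights}

Local rings are not assumed to be Noetherian unless they are called regular. Our reference for Kac--Moody algebras is \cite{Kac}.

\begin{setting}\label{S1}
Let $n>c\ge3$ and $t\ge1$. Let $\g$ be the Kac--Moody algebra over $\mathbb Q$ whose diagram consists of two paths $\alpha_1,\dots,\alpha_{n-1}$ and $\gamma_1,\dots,\gamma_t$ and an edge joining $\gamma_1$ to $\alpha_{c-1}$. Write $Q$ for the root lattice and $W$ for the Weyl group. Let $L$ be the irreducible module whose highest weight $\omega$ is the fundamental weight of $\alpha_1$. We regard weights as elements of $\Z\omega\oplus Q$, with a $W$-invariant form $\ip{\ }{\ }$ for which real roots have square $2$. The weights in $W\omega$ are called {\it extremal}. We give $\Z\omega\oplus Q$ additive coordinates $(k;\lambda;\nu)\in\Z\times\Z^n\times\Z^t$ by
\begin{align*}
\omega&=(0;\one_1;0), & -\alpha_i&=(0;\one_{i+1}-\one_i;0),\\
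-\gamma_1&=(1;\one_1+\dots+\one_{c-1};\one_1), & -\gamma_j&=(0;0;\one_j-\one_{j-1})\quad(j\ge2),
\end{align*}
where the $\one_i$ are unit vectors, and we call $k$ the {\it level}. For a set $F$ of indices put $\one_F=\sum_{i\in F}\one_i$ and $\lambda(F)=\sum_{i\in F}\lambda_i$.
\end{setting}

The reflections in the simple roots other than $\gamma_1$ permute the $\lambda_i$ and the $\nu_j$. The roots of level one are $\theta_{F,j}=(1;\one_F;\one_j)$ with $|F|=c-1$, and every root of positive level is a sum of these. The weights of $L$ of level zero are $\varepsilon_i=(0;\one_i;0)$, and those of level one are $(1;\one_F;\one_j)$ with $|F|=c$. Hence every weight $\chi=(k;\lambda;\nu)$ of $L$ satisfies
\begin{equation}\label{linear}
\lambda_i,\nu_j\ge0,\qquad \sum\lambda_i=(c-1)k+1,\qquad \sum\nu_j=k,\qquad \lambda_i\le k\ \text{ if }k\ge1 .
\end{equation}
The Cartan matrix gives
\begin{equation}\label{pairing}
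\ip{\chi}{\theta_{F,j}}=\lambda(F)+\nu_j-(c-2)k-1 .
\end{equation}
If $\chi$ is extremal, then
\begin{equation}\label{quadratic}
\sum\lambda_i^2+\sum\nu_j^2=(c-2)k^2+2k+1
\qquad\text{and}\qquad
\ip{\chi}{\chi-\varepsilon_i}=k+1-\lambda_i .
\end{equation}
Indeed, the first equation holds for $\omega$ and is preserved by the simple reflections. In the second we may take $i=1$, and then both sides are the coefficient of $\alpha_1$ in $\omega-\chi$.

Let $L_\Z$ be the lattice generated by a highest weight vector under the divided powers of the Chevalley generators. For extremal $\chi$ let $v_\chi$ generate its weight space. For a ring $R$ set $L_R=L_\Z\otimes R$, and let $\widehat L_R$ be the product of the weight spaces of $L_R$. Each real root $\beta$ gives operators $x_\beta(a)$, $a\in R$, and an action of a copy $\SL_2^\beta(R)$ of $\SL_2(R)$. The torus $\mathbb T(R)={\rm Hom}(\Z\omega\oplus Q,R^\times)$ acts as well. Together with the roots of level zero it gives an action of $\GL_n\times\GL_t$.

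For a closed set $\Psi$ of negative or of positive roots we use the pro-unipotent group scheme $U_\Psi$ over $\Z$; see \cite[Section 3]{Rou} or \cite[Chapter 8]{Mar}. In characteristic zero it is $\exp\prod_{\beta\in\Psi}\g_\beta$. As a scheme it is an affine space, possibly of infinite dimension. Its $R$-points act on $\widehat L_R$ if $\Psi$ is negative and on $L_R$ if $\Psi$ is positive, changing weights by sums of elements of $\Psi$. We need two properties.
\begin{itemize}
\item If $\Psi$ is the disjoint union of closed sets $\Psi'$ and $\Psi''$, then multiplication $U_{\Psi'}\times U_{\Psi''}\to U_\Psi$ is an isomorphism of schemes. If $\Psi$ is a finite set of real roots, each element of $U_\Psi(R)$ is uniquely a product $\prod x_\beta(a_\beta)$ in any prescribed order.
\item The torus normalizes $U_\Psi$, and so does $\SL_2^\beta$ if $\bigoplus_{\alpha\in\Psi}\g_\alpha$ is stable under $\g_{\beta}$ and $\g_{-\beta}$.
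\end{itemize}
Write $U^{\pm}$ for the groups of all positive and all negative roots, $B^-=\mathbb T U^-$, and $N\subset U^-$ for the group of the roots of positive level.

For a local ring $(R,\m)$, let $\X(R)\subset\widehat L_R$ be the orbit of $v_\omega$ under the group generated by $B^-(R)$ and the $\SL_2^\alpha(R)$ with $\alpha$ simple. It is stable under $\GL_n(R)\times\GL_t(R)$. The components of $v\in\X(R)$ in levels zero and one are written
\[
f=\sum f_ie_i\in R^n\qquad\text{and}\qquad (z_1,\dots,z_t)\in\Big(\bigwedge\nolimits^{c}R^n\Big)^t .
\]
The operator $x_{\theta_{F,j}}(a)$ fixes $f$ and adds $\pm a\,e_F\wedge f$ to $z_j$. The group $B^-$ acts on $f$ by lower triangular matrices, so it preserves each ideal $(f_1,\dots,f_i)$. Finally, let $\bar v$ be the reduction of $v$ modulo $\m$. The weights of least level at which $\bar v$ has a nonzero component are the {\it leading weights} of $v$. They do not change under $N(R)$.

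For extremal $\chi$, let $\Inv(\chi)$ be the set of positive roots $\beta$ with $\ip{\chi}{\beta}<0$. It is a finite closed set of real roots.

\begin{lemma}\label{normal}
Every $v\in\X(R)$ can be written as
\[
v=b\prod_{\beta\in\Inv(\chi)}x_\beta(t_\beta)\,v_\chi
\]
with $\chi$ extremal, $b\in B^-(R)$, and $t_\beta\in\m$. The order of the factors may be prescribed.
\end{lemma}

\begin{proof}
Let $U^+(\m)$ be the kernel of reduction modulo $\m$. The positive roots outside $\Inv(\chi)$ form a closed set whose group fixes $v_\chi$. So it suffices to show that $\bigcup_\chi B^-(R)U^+(\m)v_\chi$ is stable under $H=\SL_2^\alpha(R)$ for each simple root $\alpha$. Let $U'$ be the group of the positive roots other than $\alpha$. Then $H$ normalizes $U'(\m)$, and likewise $HB^-(R)\subset B^-(R)H$. Thus we need only consider vectors $huv_\chi$ with $h\in H$ and $u\in U'(\m)$.

Let $s\in H$ lift the reflection in $\alpha$. Absorbing $s$ into $h$ if necessary, we may assume $\ip{\chi}{\alpha}\ge0$, so that $x_\alpha(R)$ fixes $v_\chi$. As $R$ is local, either $h\in B^-(R)\,x_\alpha(R)$ or $h\in B^-(R)\,x_\alpha(\m)\,s$. In the first case $huv_\chi\in B^-(R)U'(\m)v_\chi$. In the second, $huv_\chi\in B^-(R)U^+(\m)\,sv_\chi$.
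\end{proof}

The weight $\chi$ in Lemma~\ref{normal} is the highest weight occurring in $\bar v$. We call it the {\it top weight} of $v$. It is a leading weight, and it does not change under $B^-(R)$.

Every local ring $R$ is a quotient of a local domain $\widetilde R$ of characteristic zero, namely a localization of a polynomial ring over $\Z$. Since the generators of our group lift, every $v\in\X(R)$ lifts to $\X(\widetilde R)$.

\begin{lemma}\label{cocycle}
Let $v\in\X(R)$. If some $f_i$ is a unit, then $v\in N(R)f$. In all cases $f\wedge z_j=0$ for every $j$.
\end{lemma}

\begin{proof}
If some $f_i$ is a unit, the top weight $\chi$ has level zero. Then so do the roots in $\Inv(\chi)$, and the first claim follows from Lemma~\ref{normal}. For the second we lift $v$ to $\widetilde R$ and pass to the quotient field. There either $f=0$, or $v\in Nf$ and each $z_j$ is a multiple of $f$ in the exterior algebra.
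\end{proof}

Thus the $z_j$ are cocycles in the Koszul complex $(\bigwedge^\bullet R^n, f\wedge)$, whose cohomology we denote by $H^\bullet(f;R)$. We say that $v$ {\it represents} an ideal $I$ if $I=(f_1,\dots,f_n)$ and the classes of $z_1,\dots,z_t$ generate $H^c(f;R)$.

Exchanging the arms $\alpha_c,\dots,\alpha_{n-1}$ and $\gamma_1,\dots,\gamma_t$ gives the diagram for $(c+t,n-c)$ in place of $(n,t)$, with the same set $\X(R)$. We mark the data of this second structure with a star. Up to signs, and with $z_j(1,\dots,c)$ the coefficient of $e_1\wedge\dots\wedge e_c$ in $z_j$,
\begin{equation}\label{swap}
\begin{gathered}
f^*=\big(f_1,\dots,f_c,\ z_1(1,\dots,c),\dots,z_t(1,\dots,c)\big),\\
k^*=\lambda_{c+1}+\dots+\lambda_n,\qquad k^*-\lambda^*_i=k-\lambda_i\ \text{ for } i\le c .
\end{gathered}
\end{equation}

\begin{proposition}\label{exist}
Let $I$ be a licci ideal of height $c\ge3$ in a regular local ring $R$. For all large $n$ and $t$, some $v\in\X(R)$ represents $I$.
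\end{proposition}

\begin{proof}
Suppose that $f_1,\dots,f_c$ is a regular sequence, generating $\mathfrak a$. Then $z\mapsto z(1,\dots,c)$ identifies $H^c(f;R)$ with $(\mathfrak a:(f))/\mathfrak a$. So $v$ represents $(f)$ if and only if $(f^*)=\mathfrak a:(f)$, and the same holds with the two structures exchanged.

Now let $v$ represent an ideal $J$, and let $J'=\mathfrak a:J$ and $J=\mathfrak a:J'$ with $\mathfrak a\subset J$ generated by a regular sequence of length $c$. If $n\ge\mu(J)+c$, an element of $\GL_n(R)$ makes $f_1,\dots,f_c$ generate $\mathfrak a$. Then $(f^*)=J'$, and $v$ represents $J'$ in the second structure. The vector $v_\omega$ represents $J=R$, and taking $J'=\mathfrak a$ reaches any complete intersection. From there we follow a chain of links to $I$.
\end{proof}

\section{Regular sequences in licci ideals}

The goal of this section is the following result. For $\m$-primary monomial ideals, compare \cite[Proposition 2.2]{HPU1}.

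\begin{theorem}\label{local}
Let $(R,\m)$ be a regular local ring and $I$ a licci ideal of height $c$. Let $g_1,\dots,g_p$ be a system of parameters of $R$ such that $\mathfrak a=(g_1,\dots,g_{c-1})\subset I$. Then
\[
\m^{\mu(I/\mathfrak a)-1}\not\subset(g_1,\dots,g_p).
\]
\end{theorem}

We will write the socle generator of $R/(g_1,\dots,g_p)$ as a determinant and count the factors in each of its terms. The count takes place in a polynomial ring over $\Z$.

\begin{setting}\label{S2}
Let $\chi=(k;\lambda;\nu)$ be an extremal weight with $\lambda_c\ge\dots\ge\lambda_q>0$ and $\lambda_i=0$ for $i>q$, where $q\ge c$. Set $d=q-c$ and $m=\lambda_q$. We call the $d+1$ indices $c,\dots,q$ {\it rows}, and a row $i$ is {\it short} if $\lambda_i=m$. For $\beta\in\Inv(\chi)$ let $t_\beta$ be a variable of weight $\beta$ and degree $-\ip{\chi}{\beta}\ge1$. For a monomial $A$ in these variables, $\wt A$ is its weight and $|A|$ is its number of factors, counted with multiplicity.

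Order the product $\prod x_\beta(t_\beta)$ by decreasing degree and write it as $u'u''$, where $u''$ involves the variables of degree at most $m$. Expand $u''v_\chi=\sum_AA\,w_A$ with $w_A\in L_\Z$ of weight $\chi+\wt A$, and let $c_{jA}$ be the $e_j$-coordinate of $u'w_A$. Fix monomials $A_1,\dots,A_{c-1}$ in the variables of $u''$ and a monomial $B$ that occurs in $\det(c_{jA_l})_{1\le j,l\le c-1}$.
\end{setting}

For $\beta\in\Inv(\chi)$ and $i\ge c$, let $y_i(\beta)$ be the coordinate $\lambda_i$ of $-\beta$. It is nonnegative: this is clear if $-\beta$ has positive level, and in level zero it follows from the ordering of the rows. We say that $t_\beta$ {\it moves} $i$ if $y_i(\beta)>0$. Applying \eqref{linear} to the weight $s_\beta\chi=\chi+(\deg t_\beta)\beta$ gives
\begin{equation}\label{xy}
\deg t_\beta\cdot y_i(\beta)\le\lambda_i\qquad\text{for } i\ge c .
\end{equation}
In particular the variables of $u'$ move no short row. Each $A_l$ has $c_{jA_l}\neq0$ for some $j<c$, and therefore
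\begin{equation}\label{sumy}
\sum_{\text{factors }t_\beta\text{ of }A_l}y_i(\beta)=m\qquad\text{for every short row } i .
\end{equation}

For $p\ge c-1$, let $\fl_p$ be the Levi subalgebra obtained by deleting the nodes $\alpha_p,\dots,\alpha_{n-1}$, and let $W_p$ be its Weyl group. An element of $Q$ lies in the root lattice of $\fl_p$ if and only if its coordinates $\lambda_i$ vanish for $i>p$.

\begin{lemma}\label{threshold}
In Setting~\ref{S2}, let $X(\xi)$ be the total degree of those factors of $A_1\cdots A_{c-1}B$ that have degree at most $\xi$. For every real $\xi\ge m$,
\[
X(\xi)\ \ge\ c-2+\sum_{i\ge c,\ \lambda_i\le\xi}\lambda_i .
\]
\end{lemma}

\begin{proof}
Let $p\ge c-1$ be such that an index $i\ge c$ has $\lambda_i\le\xi$ exactly when $i>p$. Let $B_1$ be the product of the factors of $B$ of degree greater than $\xi$. By \eqref{xy}, the roots of these factors belong to $\fl_p$.

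The determinant is the value of $e_1^*\wedge\dots\wedge e_{c-1}^*$ on $u'(w_{A_1}\wedge\dots\wedge w_{A_{c-1}})$. This functional is a lowest weight vector of weight $-\pi$, where $\pi=\varepsilon_1+\dots+\varepsilon_{c-1}$. The variables of degree greater than $\xi$ stand on the left in $u'$. So the occurrence of $B$ shows that $\eta=\pi-\wt B_1$ is a weight of the integrable $\fl_p$-module with highest weight $\pi$. Hence $\eta$ lies in the convex hull of $W_p\pi$ \cite[Proposition 11.3]{Kac}.

Now $X(\xi)=\ip{\chi}{(c-1)\chi-\eta}$ is an affine function of $\eta$. For $w\in W_p$ write $w^{-1}\chi=(k';\lambda';\nu')$. By \eqref{quadratic} and \eqref{linear}, the value of this function at $w\pi$ is
\[
\sum_{j<c}(k'+1-\lambda'_j)=c-2+\sum_{i\ge c}\lambda_i' .
\]
Since $\lambda_i'=\lambda_i$ for $i>p$ and all $\lambda'_i$ are nonnegative, the lemma follows.
\end{proof}

The next lemma handles a borderline case, which is needed only when $c\ge4$.

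\begin{lemma}\label{root}
In Setting~\ref{S2}, assume that $m\ge2$ and that a variable $t_\beta$ of degree $m$ moves exactly $Y\ge2m+1$ short rows. Then $Y\le2m+2$ and
\[
\sum_{l}\max\{|A_l|-m,0\}\ge Y-2m .
\]
\end{lemma}

\begin{proof}
Permuting the short rows fixes $\chi$, so we may assume that $\beta$ moves the last $Y$ rows. Set $p=q-Y$. The extremal weight $s_\beta\chi$ has vanishing coordinates $\lambda_i$ for $i>p$, so $ws_\beta\chi=\omega$ for some $w\in W_p$. Then $w\chi=\omega+m\rho$, where $\rho=-w\beta$ is a negative real root. Choose $w$ so that the coefficient $M$ of $\alpha_{c-1}$ in $-\rho$ is minimal.

Along each of the three arms that start at $\alpha_{c-1}$, list the successive differences of the coefficients of $-\rho$, ending with the last coefficient. This gives three lists, each with sum $M$. The first is $\epsilon_j=k(\rho)-\lambda_j(\rho)$ for $j<c$, and $\epsilon_1=-\ip{\omega}{\rho}=m$. The second is $\lambda_i(\rho)$ for $i\ge c$, and it has the entry $1$ at each of the last $Y$ rows. The third comes from the arm $\gamma_1,\dots,\gamma_t$. We use the following facts.
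\begin{itemize}
\item The squares of all entries add up to $M^2+2$, because $\ip{\rho}{\rho}=2$.
\item The Weyl group of each arm permutes its list. Hence the entries of a negative root with $M\ge1$ are nonnegative.
\item For any choice of one entry from each list, with sum $M+\delta$, some reflection subtracts $\delta$ from these entries and from $M$. If $M\ge2$, the new root still involves $\alpha_{c-1}$, so its entries are nonnegative. Hence two entries from different lists have sum at most $M$.
\end{itemize}

We first show that $M=Y$. Let $a=\max_{j\ge2}\epsilon_j$, let $b$ be the largest entry of the third list, and suppose that $l=\max_{c\le i\le p}\lambda_i(\rho)$ is positive. The minimality of $M$ gives $s:=M-a-l-b\ge0$. From
\[
M^2+2\le m^2+a(M-m)+Y+l(M-Y)+bM
\]
we get $2+Ms+Y(l-1)\le m(m-a)$. Also $m+b\le M$, that is, $m-a\le l+s$. Thus $2+(M-m)s+Y(l-1)\le ml$. Since $M\ge Y>2m$, this forces $l=1$ and $s=0$, and then $a=m-1$ and $b=M-m$. Now
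\[
M^2+2\le m^2+(m-1)(M-m)+M+(M-m)^2+m^2 ,
\]
which gives $M\le2m$, a contradiction. So $M=Y$, and all nonzero entries of the second list equal $1$.

Next we claim that
\begin{equation}\label{lists}
M\le2m+2\qquad\text{and}\qquad\sum_{j\ge2}\max\{\epsilon_j+1-m,0\}\ge M-2m .
\end{equation}
From now on let $a$ be the largest of all the $\epsilon_j$. We have $M^2+2\le M+(a+b)M$ and $a+b\le M$, so $a+b=M$. Put $V=\sum_j\epsilon_j(a-\epsilon_j)$, and let $V'$ be the analogous sum for the third list and $b$. Then $V+V'=M-2$.

Suppose $a>b$. Then $a>m$, and the other entries of the first list have sum $b$ and include $m$. So $V\ge ab-m^2-(b-m)^2$, and hence
\[
(a-b)(b-1)+2m(b-m)\le2(b-1).
\]
If $b>m$ then $m(b-m)\ge b-1$, which is impossible. So $b=m$ and $a=M-m\le m+2$, and \eqref{lists} holds.

Suppose $a\le b$. Then $V'\ge a(b-a)$, so $V\le(a-1)(2-(b-a))$. Each entry strictly between $0$ and $a$ contributes at least $a-1$ to $V$. As the entries have sum $a+b>2m$ and include $m\ge2$, the nonzero entries of the first list are, up to order,
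\[
(2,2,2)\ \text{ if } b=a+2,\qquad (m,m,1)\ \text{ if } b=a+1,\qquad (m+1,m,1)\ \text{ if } b=a .
\]
In each case \eqref{lists} holds.

Finally we compare the $A_l$ with $\rho$. By \eqref{quadratic}, the function $\eta\mapsto\ip{w\chi}{w\chi-\eta}$ takes the values $m^2$ and $m\epsilon_j+1$, $j\ge2$, on $\varepsilon_1,\dots,\varepsilon_{c-1}$. The coordinates $\lambda_i$ of $w\chi$ vanish for $c\le i\le p$. So the Weyl groups of the first and third arms carry $w\chi$ to an $\fl_p$-dominant weight $\chi'=w'\chi$, and they only permute these values.

By \eqref{sumy}, the linearly independent vectors $w_{A_l}$ lie in the $\fl_p$-module generated by $v_\omega$. Their images under a lift of $w'$ have weights $\eta_l$ with $\ip{\chi'}{\chi'-\eta_l}=\deg A_l$. For $j\le c-1$, every weight of this module other than $\varepsilon_1,\dots,\varepsilon_{j-1}$ is at most $\varepsilon_j$, and each $\varepsilon_i$ has multiplicity one. As $\chi'$ is $\fl_p$-dominant, we can renumber the $A_l$ so that $\deg A_j\ge m\epsilon_j+1$ for $j\ge2$. Thus $|A_j|\ge\epsilon_j+1$, and \eqref{lists} completes the proof.
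\end{proof}

\begin{proposition}\label{count}
In Setting~\ref{S2} one has $|B|+\sum_l(|A_l|-1)\ge d$.
\end{proposition}

\begin{proof}
Let $r$ be the number of short rows and $X=X(m)=\sum\deg A_l$. The factors of $B$ have degree at least $m+1$. So for $\xi_0\in\{m,m+1\}$, Lemma~\ref{threshold} gives
\[
|B|=\int_{\xi_0}^\infty\frac{X(\xi)-X}{\xi^2}\,d\xi\ \ge\ \sum_{i=c}^q\min\Big\{1,\frac{\lambda_i}{\xi_0}\Big\}-\frac{X-c+2}{\xi_0}.
\]
Define
\[
E_l=\deg A_l-1-m(|A_l|-1),\qquad G_l=|A_l|-1-E_l .
\]
The two choices of $\xi_0$ show that $|B|+\sum(|A_l|-1)$ is at least
\[
d+1-\frac{1+\sum E_l}{m}\qquad\text{and at least}\qquad d+1-\frac{1+r-\sum G_l}{m+1}.
\]
If the proposition fails, then
\begin{equation}\label{fail}
\sum E_l\ge2m-1\qquad\text{and}\qquad\sum G_l<r-2m .
\end{equation}

With $x$ running over the degrees of the factors of $A_l$, we have
\[
E_l=m-1-\sum(m-x),\qquad G_l=\sum(m+1-x)-m .
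\]
So $E_l\le m-1$, and \eqref{fail} shows that $m\ge2$ and that at least three $E_l$ are positive. Moreover $G_l\ge|A_l|-m$. Since $y_q\le m/x\le m+1-x$ by \eqref{xy}, equation \eqref{sumy} also gives $G_l\ge0$. In particular $r>2m$.

Let $E_l>0$ and let $i$ be a short row. A factor of $A_l$ of degree $x<m$ has $x\ge2$, and so $y_i\le\lfloor m/x\rfloor\le m-x$. A factor of degree $m$ has $y_i\le1$. By \eqref{sumy}, at least $m-\sum(m-x)=E_l+1$ factors of degree $m$ move $i$. Let $Y$ be the largest number of short rows moved by one variable of degree $m$. Then $|A_l|\,Y\ge(E_l+1)r$, and hence
\begin{equation}\label{average}
G_l\ge(E_l+1)\Big(\frac rY-1\Big)\qquad\text{whenever }E_l>0 .
\end{equation}
If $Y\le2m$, summing gives $\sum G_l\ge r-2m$, contrary to \eqref{fail}.

So Lemma~\ref{root} applies. It gives $Y\le2m+2$ and $\sum G_l\ge Y-2m$, whence $r>Y$ by \eqref{fail}. Now \eqref{average} shows that three of the $G_l$ are positive, so $r\ge2m+4\ge Y+2$. Let $t_\beta$ be a variable of degree $m$ that moves $Y$ short rows. Let $\beta'$ be obtained from $\beta$ by exchanging two of these with two short rows that are not moved. Then $\ip{\beta}{\beta'}=0$ and $\ip{\chi}{\beta'}=-m$, so $s_{\beta'}s_\beta\chi=\chi+m\beta+m\beta'$. At a row moved by both roots, this weight has coordinate $-m$. This contradicts \eqref{linear}.
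\end{proof}

\noindent{\em Proof of Theorem~\ref{local}.}
Adjoining new variables to $R$, to $I$, and to the front of the sequence $g_1,\dots,g_p$, we may assume $c\ge3$. By Proposition~\ref{exist} and the action of $\GL_n(R)$, there is $v\in\X(R)$ with $I=(f_1,\dots,f_n)$ and $\mathfrak a=(f_1,\dots,f_{c-1})$. These two conditions are preserved by $B^-(R)$ and by permutations of $c,\dots,n$. Using Lemma~\ref{normal}, a permutation, and Lemma~\ref{normal} again, we arrange that
\[
v=\prod x_\beta(t_\beta)\,v_\chi\qquad\text{with } t_\beta\in\m\ \text{ and }\ \lambda_c\ge\dots\ge\lambda_n,
\]
the factors being ordered by decreasing degree. If $i\ge c$ and $\lambda_i=0$, then $\varepsilon_i$ is not $\chi$ plus a sum of positive roots, so $f_i=0$. As $I\ne\mathfrak a$, we are in Setting~\ref{S2}, and $\mu(I/\mathfrak a)\le d+1$.

For $j<c$ we have $f_j=\sum_Ac_{jA}A$, where only monomials $A\ne1$ occur by \eqref{sumy}. Let $\pi_1,\dots,\pi_p$ generate $\m$, and write $A=\sum_ib_{Ai}\pi_i$ with $b_{Ai}\in\m^{|A|-1}$. By the Cauchy--Binet formula and Proposition~\ref{count}, the maximal minors of the $(c-1)\times p$ matrix $(\sum_Ac_{jA}b_{Ai})$ lie in $\m^d$. Complete this matrix to a square matrix expressing $f_1,\dots,f_{c-1},g_c,\dots,g_p$ in terms of the $\pi_i$. Its determinant lies in $\m^d$, and it generates the socle of $R/(g_1,\dots,g_p)$ \cite[Corollary 2.3.10]{BH}. Thus $\m^d\not\subset(g_1,\dots,g_p)$.
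\qed

\begin{corollary}\label{orders}
Let $(R,\m)$ be a regular local ring and $I$ a licci ideal of height $c$. If $g_1,\dots,g_{c-1}$ are elements of $I$ whose leading forms are a regular sequence in ${\rm gr}_\m(R)$, then
\[
d(I)\le\sum_{i=1}^{c-1}(\ord g_i-1).
\]
In particular, if $\m^s\subset I$, then $d(I)\le(c-1)(s-1)$.
\end{corollary}

\begin{proof}
We may assume that the residue field is infinite. Extend the $g_i$ by general elements of $\m$ to a system of parameters. The associated graded ring of the quotient is a complete intersection with socle degree $\sum(\ord g_i-1)$. Apply Theorem~\ref{local}, noting that $\mu(I/\mathfrak a)-1\ge d(I)$. For the last assertion take $s$th powers of regular parameters.
\end{proof}

\section{Generators of small height}

We now show that the generators lying in a prime ideal of small height carry only a limited part of $\lambda$. The statement is phrased over a ring in which these generators vanish.

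\begin{theorem}\label{flat}
Adopt Setting~\ref{S1}. Let $C$ be a local ring, $v\in\X(C)$, and $\Sigma\subset\{1,\dots,n\}$ a set with $f_i=0$ for all $i\in\Sigma$. Let $2\le h\le c$, and assume that $H^i(f;C)=0$ for $i<h$. Then every leading weight $(k;\lambda;\nu)$ of $v$ satisfies
\[
\sum_{i\notin\Sigma}\lambda_i\ \ge\ (h-1)k+1 .
\]
\end{theorem}

\begin{proof}
Set $r=c-h$, and let $\zeta$ be the additive function $\lambda(\Sigma)-rk$ on weights and roots. By \eqref{linear}, the assertion is that $\zeta\le0$ on leading weights. We use induction on $h$.

\smallskip
{\it The case $h=2$.} Write $N=N_{>0}N_{\le0}$ according to the sign of $\zeta$. For each index $i$ write also $N=N_iN_i'$, where $N'_i$ corresponds to the roots with $\lambda_i=k$ and $N_i$ to those with $\lambda_i<k$. The group $N_i'$ fixes $e_i$, and over a field of characteristic zero it is the whole stabilizer of $e_i$ in $N$. On roots we have $\zeta=k-\sum_{i\notin\Sigma}\lambda_i$, so $N_i'\subset N_{\le0}$ for $i\notin\Sigma$.

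Lift $v$ to a local domain $\widetilde C$ of characteristic zero. For $i\notin\Sigma$, let $\varphi_i\in\GL_n(\widetilde C_{f_i})$ send $e_i$ to $f$ and fix the other basis vectors. By Lemma~\ref{cocycle}, over each localization of $\widetilde C_{f_i}$ at a prime there is a unique $u_i\in N_i$ with $\varphi_i^{-1}v=u_ie_i$. By uniqueness, $u_i\in N_i(\widetilde C_{f_i})$. The element $g_i=\varphi_iu_i\varphi_i^{-1}\in N$ satisfies $g_if=v$. Hence $g_j^{-1}g_i\in\varphi_jN_j'\varphi_j^{-1}$ over $\widetilde C_{f_if_j}$.

Now pass to $C$. There $\varphi_j$ involves only indices outside $\Sigma$, so it normalizes $N_{\le0}$. Therefore the $N_{>0}$-components of $g_i$ and $g_j$ agree over $C_{f_if_j}$. Since $H^0(f;C)=H^1(f;C)=0$, the ring of sections of the open set $\bigcup_iD(f_i)$ is $C$. Thus these components come from one element $g\in N_{>0}(C)$. Over each $C_{f_i}$ we have $g^{-1}v\in N_{\le0}f$, so $g^{-1}v$ has no component with $\zeta>0$. It has the same leading weights as $v$, and this case is proved.

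\smallskip
{\it The case $h\ge3$.} Suppose the theorem fails, and choose a counterexample whose leading weights have the least level $k$. Clearly $k\ge1$. Renumber so that $\Sigma$ is an initial segment. Then $\zeta\le0$ on negative roots of level zero, so the top weight $\chi=(k;\lambda;\nu)$ has
\[
\Delta:=\zeta(\chi)\ge1 .
\]
Moreover $B^-(C)$ preserves the hypotheses, so we may assume $\bar v=v_\chi$. After this, any renumbering of the indices keeps $\chi$ as the top weight.

Let $\sigma_1\ge\sigma_2\ge\cdots$ be the $\lambda_i$ with $i\in\Sigma$, and let $\tau_1\ge\tau_2\ge\cdots$ be the other $\lambda_i$. There are at least $r+1$ of the former by \eqref{linear}, and at least $h$ of the latter by the assumption on $H^\bullet(f;C)$. We may assume that $\nu_1$ is the largest $\nu_j$. Set
\[
P=\sum_{i>r+1}\sigma_i,\qquad P'=\sum_{i\le h-2}(k-\tau_i).
\]

We will use the following normalization. The Koszul complex of $f$ is the tensor product of $\bigwedge C^\Sigma$ and the Koszul complex of $(f_i)_{i\notin\Sigma}$, and the latter is exact in degrees less than $h$. So the part of the cocycle $z_j$ with more than $r$ indices in $\Sigma$ is a coboundary. Applying an element of $N(C)$, which changes neither $f$ nor the top weight, we can achieve:
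\begin{equation}\label{star}
\text{no $z_j$ has a term with more than $r$ indices in $\Sigma$.}
\end{equation}

{\it Step 1: $P\ge\Delta$ and $P'\ge\Delta$.} Let $f_1',f_2',\dots$ be the entries of $f$ that correspond to $\tau_1,\tau_2,\dots$. Adjoin variables $T_{ij}$ to $C$ and localize at the extension of the maximal ideal. For $i=1,\dots,h-1$ in turn, replace $f_i'$ by $f_i'+\sum_{j>i}T_{ij}f_j'$. These operations fix $v_\chi$ because $\tau_i\ge\tau_j$. By McCoy's theorem on zerodivisors in polynomial rings, $f_1',\dots,f_{h-1}'$ is now a regular sequence.

Modulo $f_1'$, the case $h-1$ of the theorem gives $\sum_{i\ge2}\tau_i\ge(h-2)k+1$. This says that $\Delta\le k-\tau_1$. In particular $\Delta\le P'$ and $\Delta\le k$.

Next place the indices of $\sigma_1,\dots,\sigma_{r+1},\tau_1,\dots,\tau_{h-1}$ in the first $c$ positions, and arrange \eqref{star}. By \eqref{swap}, the only nonzero entries of $f^*$ are $f_1',\dots,f_{h-1}'$. The top weight $\chi$ is leading for the second structure as well. So the case $h-1$ applies to that structure, and by \eqref{swap} it gives $\sum_{i\le h-1}(k-\tau_i)\le k^*-1$. Since $k^*-1=\sum_{i\le c}(k-\lambda_i)-k$, we obtain $\sigma_1+\dots+\sigma_{r+1}\le rk$. Hence $\Delta\le P$.

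\smallskip
{\it Step 2: if $\theta$ is a root of level one with $\zeta(\theta)\ge0$ and $\delta=\ip{\chi}{\theta}>0$, then $\Delta\le\delta\,\zeta(\theta)$.} Renumber so that $\theta=-\gamma_1$, and arrange \eqref{star}. Apply $x_{\gamma_1}(T)$ over $C[[T]]$. This fixes $f_i$ for $i<c$ and adds $\pm T\,z_1(1,\dots,c-1,i)$ to $f_i$ for $i\ge c$. At least $r$ of the indices $1,\dots,c-1$ lie in $\Sigma$, so by \eqref{star} we still have $f_i=0$ for $i\in\Sigma$. The Koszul cohomology still vanishes in degrees less than $h$, by $T$-adic approximation. Both properties persist when we localize at the kernel of $C[[T]]\to\kappa[[T]]$, where $\kappa$ is the residue field of $C$.

Over the new residue field $\kappa((T))$, a computation in $\SL_2$ gives
\[
x_{\gamma_1}(T)B^-(\kappa)v_\chi\subset B^-x_{\gamma_1}(T')v_\chi\subset B^-v_{s_\theta\chi}
\]
with $T'\neq0$; the last inclusion holds because $\ip{\chi}{\gamma_1}<0$. So the new top weight is $\chi-\delta\theta$, of level less than $k$. By the minimality of $k$, we have $\zeta(\chi-\delta\theta)\le0$.

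\smallskip
{\it Step 3.} Let $\theta_0$ be the root of level one given by the indices of $\sigma_1,\dots,\sigma_r$, $\tau_1,\dots,\tau_{h-1}$, and $\nu_1$. Then $\zeta(\theta_0)=0$, so $s:=-\ip{\chi}{\theta_0}\ge0$ by Step 2. Note that $\sigma_{r+2}$ exists, as $P>0$.

We bound the squares in \eqref{quadratic}. Use $\sigma_i^2\le k\sigma_i-(k-\sigma_i)\sigma_{r+1}$ for $i\le r$, and $\sigma_i^2\le\sigma_i\sigma_{r+2}$ for $i\ge r+2$. Similarly, use $\tau_i^2\le k\tau_i-(k-\tau_i)\tau_{h-2}$ for $i\le h-2$, and $\tau_i^2\le\tau_i\tau_{h-1}$ for $i\ge h$. Since $\sum\sigma_i=rk+\Delta$ and $\sum\tau_i=(h-1)k+1-\Delta$, this gives
\begin{align*}
\sum\sigma_i^2&\le k\sum_{i\le r}\sigma_i+\Delta\sigma_{r+1}-P(\sigma_{r+1}-\sigma_{r+2}),\\
\sum\tau_i^2&\le k\sum_{i\le h-1}\tau_i-(\Delta-1)\tau_{h-1}-P'(\tau_{h-2}-\tau_{h-1}).
\end{align*}
Add these to $\sum\nu_j^2\le k\nu_1$, and use \eqref{pairing}, \eqref{quadratic}, and $\tau_{h-1}\le k$. We obtain
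\begin{equation}\label{noether}
ks+P(\sigma_{r+1}-\sigma_{r+2})+P'(\tau_{h-2}-\tau_{h-1})<\Delta(\sigma_{r+1}-\tau_{h-1}).
\end{equation}
As $P,P'\ge\Delta$, it follows that $\tau_{h-2}<\sigma_{r+2}$. As $\Delta\le k$, it also follows that
\[
\delta:=\sigma_{r+1}-\tau_{h-1}-s>0 .
\]

Let $\theta_1$ be obtained from $\theta_0$ by replacing the index of $\tau_{h-1}$ with that of $\sigma_{r+1}$. Then $\zeta(\theta_1)=1$ and $\ip{\chi}{\theta_1}=\delta$, so $\Delta\le\delta$ by Step 2. On the other hand, \eqref{pairing} gives $\Delta-\delta=P+P'+1-\nu_1$. Therefore
\[
\sigma_{r+2}+(k-\tau_{h-2})\le P+P'<\nu_1\le k ,
\]
which contradicts $\tau_{h-2}<\sigma_{r+2}$.
\end{proof}

\section{Homogeneous ideals}

Let $S$ be a polynomial ring over a field $K$, let $\m$ be its homogeneous maximal ideal, and let $R$ be the $\m$-adic completion of $S$. The links that take a homogeneous ideal to a complete intersection need not be homogeneous. Nevertheless, the top weight respects the grading.

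\begin{setting}\label{S3}
Let $I$ be a homogeneous ideal of height $c\ge3$ such that $I_\m$ is licci, and let $D$ be the largest last shift of $S/I$. Choose $v\in\X(R)$ representing $IR$. Acting by $\GL_n(R)$, we arrange that $f$ consists of minimal homogeneous generators of $I$, of degrees $a_i$, followed by zeros, for which we set $a_i=0$. Give $e_i$ the degree $-a_i$. Then $H^c(f;S)\cong{\rm Ext}^c_S(S/I,S)$ as graded modules. Acting by $\GL_t(R)$ and $N(R)$, we arrange that each $z_j$ is homogeneous of some degree $-b_j$ with $b_j\le D$; if $z_j=0$ we set $b_j=D$. Let $\chi=(k;\lambda;\nu)$ be the top weight of $v$. As $I$ is a proper ideal, $k\ge1$.
\end{setting}

\begin{proposition}\label{degree}
In Setting~\ref{S3} one has $\sum\lambda_ia_i=\sum\nu_jb_j$. In particular $\sum\lambda_ia_i\le kD$.
\end{proposition}

\begin{proof}
Write $\deg$ for the additive function $\sum\lambda_ia_i-\sum\nu_jb_j$ on weights and roots. In levels zero and one, the coordinate of $v$ at a weight $\eta$ is homogeneous of degree $\deg\eta$.

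An extremal weight of positive level pairs positively with some root of level one, since otherwise a permutation of it would be dominant. So successive reflections in roots $\theta_1,\dots,\theta_p$ of level one, subtracting $\delta_l\theta_l$ with $\delta_l>0$, carry $\chi$ to some $\varepsilon_i$. Here $\sum\delta_l=k$. Let $\Lambda=K[T_1,\dots,T_p]/(T_1,\dots,T_p)^{k+1}$ with $\deg T_l=-\deg\theta_l$. We modify $v$ over $R\otimes_K\Lambda$ in $p$ steps, keeping $f$ and the $z_j$ homogeneous.

In step $l$ we first apply $x_{-\theta_l}(T_l)$. The new $f$ is homogeneous, and the $z_j$ change by multiples of $T_l$. The component $z_j'$ of $z_j$ of degree $-b_j$ is a cocycle, and $z_j-z_j'$ is divisible by $T_l$. Any cocycle divisible by $T_l$ has the form $\sum_jc_jz_j+f\wedge y$ with $c_j$ and $y$ divisible by $T_l$. This follows by descending induction on its order in $T_1,\dots,T_p$, because its lowest coefficients are cocycles for the original $f$ and the original $z_j$ generate $H^c(f;R)$. Hence elements of $\GL_t$ and of $N$ that are congruent to $1$ modulo $T_l$ replace each $z_j$ by $z_j'$ and fix $f$. This completes step $l$.

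Consider the coefficient of $T_1^{\delta_1}\cdots T_p^{\delta_p}$ in the final $f_i$, modulo $\m$. The vector $\bar v$ has no components of level less than $k$. In $x_{-\theta_l}(T_l)$, each factor $T_l$ lowers the level by one. The nontrivial terms of the corrections contain factors $T_l$ but do not lower the level, so they do not contribute. The coefficient is therefore obtained by applying to $\bar v$ the $\delta_l$th divided powers of the root vectors for $-\theta_l$, in order, and taking the $e_i$-coordinate. Up to sign, it is the coordinate of $\bar v$ at $\chi$, which is nonzero. Since $f_i$ is homogeneous of degree $a_i$, we get $a_i=-\sum\delta_l\deg\theta_l$. This says that $\deg\chi=0$.
\end{proof}

\begin{theorem}\label{main}
Let $S$ be a polynomial ring over a field and $I$ a homogeneous ideal of height $c$ such that $I$, or merely $I_\m$, is licci. Let $D$ be the largest last shift in the minimal free resolution of $S/I$. Let $\ell_i$ be the least integer such that the forms in $I$ of degree at most $\ell_i$ generate an ideal of height at least $i$. Then
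\[
\mu(I)\ \le\ \ell_1+\dots+\ell_{c-1}+1\ \le\ D .
\]
In particular, $d(I)\le\reg(S/I)$.
\end{theorem}

\begin{proof}
We may assume that $K$ is infinite. Adjoining a new variable to $S$ and to $I$ raises $c$ and all three terms by one, so we may also assume $c\ge3$. The ideal $I$ contains a regular sequence of forms of degrees $\ell_1,\dots,\ell_{c-1}$. So the first inequality follows from Corollary~\ref{orders}.

For the second we adopt Setting~\ref{S3} and put $\ell_0=0$. Let $0\le r\le c-2$ and $\ell_r<j\le\ell_{r+1}$, and set $\Sigma=\{i: a_i<j\}$. The $f_i$ with $i\in\Sigma$ lie in a prime ideal $\mathfrak p$ of $R$ of height at most $r$. The image of $I$ in $R/\mathfrak p$ has height at least $c-r$, so it contains $c-r$ elements that are part of a system of parameters. By Hochster and Huneke \cite{HH92,HH95}, the complete local domain $R/\mathfrak p$ has an algebra in which every system of parameters is a regular sequence and the maximal ideal extends to a proper ideal. Let $C$ be its localization at a maximal ideal containing that extension. The map $R\to C$ is local, so $\chi$ is a leading weight of the image of $v$ in $\X(C)$. Theorem~\ref{flat} with $h=c-r$ gives
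\[
\sum_{a_i\ge j}\lambda_i\ge(c-1-r)k+1 .
\]
Summing over $j=1,\dots,\ell_{c-1}$ and using Proposition~\ref{degree}, we obtain
\[
kD\ \ge\ \sum_i\lambda_ia_i\ >\ k\sum_{r=0}^{c-2}(c-1-r)(\ell_{r+1}-\ell_r)\ =\ k(\ell_1+\dots+\ell_{c-1}).
\]
This proves the second inequality. Finally, $\reg(S/I)=D-c$ because $S/I$ is Cohen--Macaulay.
\end{proof}

\begin{example}
Both inequalities are sharp in every height $c\ge2$ and every degree $a$. In $K[x_1,\dots,x_c]$ set
\[
I_1=\m,\qquad I_a=(x_2^a,\dots,x_c^a)+x_1I_{a-1}.
\]
The regular sequences $x_1^{a-1},x_2^a,\dots,x_c^a$ and $x_1^a,x_2^a,\dots,x_c^a$ give a double link from $I_{a-1}$ to $I_a$, so $I_a$ is licci. It is minimally generated by $(c-1)a+1$ monomials of degree $a$. The largest degree of a monomial outside $I_a$ is $(c-1)(a-1)$, so $D=(c-1)a+1$ as well. For another example of equality see \cite[Example 2.4]{HPU1}.
\end{example}

Parts (b) and (c) of the next corollary use the reductions given in \cite[Section 1]{HPU2} and in the proof of \cite[Theorem 2.8]{HPU1}.

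\begin{corollary}\label{cors}
Let $S$ be a polynomial ring over a field and $I$ a homogeneous ideal of height $c$.
\begin{enumerate}
\item[(a)] If $I$ is licci and generated in degree $a$, then $\mu(I)\le(c-1)a+1$.
\item[(b)] If $I$ is a licci squarefree monomial ideal, then $\mu(I)\le\dim S$, the ideal $I$ is of linear type, and its Rees algebra is Cohen--Macaulay.
\item[(c)] If an initial ideal ${\rm in}(I)$ with respect to a term order is licci, then $d(I)\le\reg(S/I)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (a) we have $\ell_i=a$ for all $i\le c$. In (b), the Taylor resolution gives $D\le\dim S$, so $\mu(I)\le\dim S$. The validity of this inequality for all licci squarefree monomial ideals implies the other two assertions \cite[Conjecture 1.1 and the discussion before it]{HPU2}. In (c), the rings $S/I$ and $S/{\rm in}(I)$ are Cohen--Macaulay with the same Hilbert series. So they have the same regularity, and $d(I)\le d({\rm in}(I))$.
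\end{proof}

\begin{remark}
Let $I$ be an $\m$-primary ideal of a regular local ring $(R,\m)$. If its ideal of leading forms $I'\subset{\rm gr}_\m(R)$ is licci, then $d(I)\le d(I')\le\reg({\rm gr}_\m(R)/I')$ by Theorem~\ref{main}, and so $\m^{d(I)}\not\subset I$. If we only know that $I$ is licci, Theorem~\ref{local} still applies. What is missing for the local conjecture is a version of the second inequality of Theorem~\ref{main} without a grading.
\end{remark}

\begin{thebibliography}{HPU2}

\bibitem[BH]{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, revised edition, Cambridge University Press, 1998.

\bibitem[GNW1]{GNW1} L. Guerrieri, X. Ni, and J. Weyman, \emph{The linkage class of a grade three complete intersection}, arXiv:2412.00399.

\bibitem[GNW2]{GNW2} L. Guerrieri, X. Ni, and J. Weyman, \emph{Generic models of licci ideals parametrized by Schur functors}, arXiv:2506.09598.

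\bibitem[HH92]{HH92} M. Hochster and C. Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. \textbf{135} (1992), 53--89.

\bibitem[HH95]{HH95} M. Hochster and C. Huneke, \emph{Applications of the existence of big Cohen--Macaulay algebras}, Adv. Math. \textbf{113} (1995), 45--117.

\bibitem[HPU1]{HPU1} C. Huneke, C. Polini, and B. Ulrich, \emph{On the number of generators of licci ideals}, arXiv:2606.11467.

\bibitem[HPU2]{HPU2} C. Huneke, C. Polini, and B. Ulrich, \emph{Restrictions on the Betti tables of licci ideals}, arXiv:2608.06019.

\bibitem[HU87]{HU87} C. Huneke and B. Ulrich, \emph{The structure of linkage}, Ann. of Math. \textbf{126} (1987), 277--334.

\bibitem[Kac]{Kac} V. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[MMM]{MMM} P. Mantero, M. Mastroeni, and J. McCullough, \emph{Quadratic and Koszul licci ideals}, arXiv:2611.01224.

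\bibitem[Mar]{Mar} T. Marquis, \emph{An introduction to Kac--Moody groups over fields}, EMS Textbooks in Mathematics, European Mathematical Society, 2018.

\bibitem[Rou]{Rou} G. Rousseau, \emph{Groupes de Kac--Moody d\'eploy\'es sur un corps local, II. Masures ordonn\'ees}, Bull. Soc. Math. France \textbf{144} (2016), 613--692.

\end{thebibliography}

\end{document}
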